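\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\Sb}{\mathbf S}
\newcommand{\M}{\mathbf M}
\newcommand{\AQ}{\mathcal A_Q}
\newcommand{\SQ}{\mathscr A_Q}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

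\title[Two-dimensional area-minimizing currents mod$(q)$]{The Structure of Two-Dimensional Area-Minimizing Currents Mod$(q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the interior structure of two-dimensional area-minimizing currents mod$(q)$ in Euclidean space, for every $q\ge3$ and every codimension. We show: (i) the singular set is a locally finite graph, of locally finite length, with real-analytic edges; (ii) near every point the current is a finite sum of branched minimal disks and of embedded minimal sectors glued along these edges. In particular, branch points never accumulate in the interior. The main tool is a Hopf lemma for the distance between the sheets of a minimizer at a boundary point or a corner.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $T$ be a two-dimensional area-minimizing current mod$(q)$ in an open subset of $\R^{2+n}$ (see \cite{DHMS2} for the definitions). Two classical theorems suggest what $T$ should look like. For $q=3$ and $n=1$, Taylor \cite{T} proved that it consists of smooth sheets meeting in threes along curves. For integer coefficients and any $n$, Chang \cite{Ch} proved that a minimizer is locally a finite sum of branched disks (see also \cite{DSS}). For general $q$ and $n$, junction curves and branch points occur together, and several junction curves may end at one point.

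The general regularity theory is due to De Lellis, Hirsch, Marchese and Stuvard \cite{DHMS1,DHMS2}, and was sharpened by De Lellis, Minter and Skorobogatova \cite{DMS}. In dimension two, \cite{DMS} shows that the singular set is the union of a $C^{1,\beta}$ one-dimensional submanifold and a countable set. This does not say whether the countable set can accumulate, whether infinitely many curves can approach one point, or what the surface looks like along a curve. We answer these questions.

A point of $\spt T$ is a \emph{book point} if some tangent cone there has a one-dimensional spine. Such a cone is a union of at least three half-planes, called pages, with a common boundary line.

\begin{theorem}\label{t:global}
Assume that $n\ge1$ and $q\ge3$, and that
\begin{itemize}
\item[(i)] $U\subset\R^{2+n}$ is open;
\item[(ii)] $T$ is a two-dimensional representative mod$(q)$, area-minimizing mod$(q)$ in $U$, with $\partial T=0$ mod$(q)$ in $U$.
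\end{itemize}
Then the singular set of $T$ in $U$ is the disjoint union of
\begin{itemize}
\item[(a)] a set $\mathcal P$ with no accumulation point in $U$;
\item[(b)] the set $\mathcal S$ of book points, which is a real-analytic one-dimensional submanifold.
\end{itemize}
Moreover:
\begin{itemize}
\item[(c)] near each $p\in\mathcal P$, the set $\mathcal S$ consists of finitely many arcs of finite length ending at $p$;
\item[(d)] near every point, $\spt T$ is homeomorphic to a cone over a finite graph, and $T$ is congruent mod$(q)$ to an integral current.
\end{itemize}
\end{theorem}

This follows from a description of the current itself.

\begin{theorem}\label{t:local}
Let $T$ be as in Theorem \ref{t:global} and let $p\in U\cap\spt T$. Near $p$, $T$ is congruent mod$(q)$ to a finite sum of currents whose supports meet only at $p$. Each summand has one of the following forms.
\begin{itemize}
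\item[(a)] It is a multiple of a branched minimal disk, embedded away from $p$.
\item[(b)] It is a finite sum $\sum_jQ_j\cur{M_j}$ with $1\le Q_j<q/2$, where the $M_j$ are pairwise disjoint minimal graphs over curvilinear plane sectors with vertex $p$. The two sides of each $M_j$ belong to a finite family of real-analytic arcs of finite length, which issue from $p$ and are otherwise disjoint. Away from $p$, each $M_j$ is real-analytic up to its sides. Along each arc the adjacent $M_j$ have pairwise distinct conormals $\nu_j$, and $\sum Q_j=q$, $\sum Q_j\nu_j=0$.
\end{itemize}
If $p$ is a book point, there is a single summand, of the form (b). Its two arcs form one real-analytic curve through $p$, the $M_j$ are real-analytic up to this curve, and there is exactly one $M_j$ for each page of the tangent cone.
\end{theorem}

Thus a page of multiplicity $k$ corresponds to a single sheet counted $k$ times, in any codimension.

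The local structure at book points was known in codimension one \cite{W1,DHMSS,MW}, and when all pages have multiplicity one \cite[Corollary 1.3]{DMS}. Skorobogatova, Spolaor and Stuvard \cite{SSS} described $T$ near flat singular points of density $q/2$ in codimension one, and proved that such points are isolated among themselves in every codimension. They also announce forthcoming work with Hirsch, excluding the accumulation of branch points at book points and at these flat points. I have not seen that work; as announced, it would overlap with these two cases of Theorem \ref{t:local}. I know of no earlier general result at the remaining points, where the link of a tangent cone is a geodesic network with multiplicities.

The closest result to our main step is the boundary theorem of De Lellis, Nardulli and Steinbr\"uchel \cite{DNS}. It separates the sheets of a two-dimensional integral minimizer along a sufficiently smooth boundary curve of higher multiplicity. It does not apply here, since junction curves are initially only $C^{1,\beta}$ and form corners. Also, interior singularities can accumulate at a smooth prescribed boundary \cite{DDHM}, so the conclusion is not a formality.

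\begin{remark}
We work only in Euclidean space and in dimension two. Unlike \cite{DMS}, we make no claim about curved ambient manifolds or higher dimensions.
\end{remark}

\subsection{Structure of article}
The whole proof studies one function: the diameter $s(x)$ of the fiber of $\spt T$ over a point $x$ of a plane.

In Part 1 we treat integral minimizers over a sector. Section \ref{s:lin} shows that $s$ behaves like the diameter of a multi-valued Dirichlet minimizer. True minimal graphs play the role of Almgren's center manifold there; comparisons with minimal graphs also appear in \cite{BD,BDF}. Sections \ref{s:uc} and \ref{s:sector} show that $s$ cannot vanish to infinite order at the vertex, by touching $\log s$ from above with a barrier. Interior contact is excluded by a Carleman estimate (compare \cite{HS} for stationary $Q$-valued maps), and boundary contact by a Liouville theorem that uses minimality. We then show that sheets which are connected to each other must approach one another faster than linearly. The two facts together force the sheets to be disjoint.

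In Part 2 we cut a minimizer mod$(q)$ into such sectors. This requires control of junction curves with very small opening angle, and a fixed tangent cone at each point. For the latter we combine an epiperimetric comparison with the \L ojasiewicz inequality, in the tradition of \cite{W2,Si,ESV}.

\subsection{Notation}
\begin{align*}
&(x,y),\ \mathbf p&&\text{points of $\R^2\times\R^n$, and the projection onto $\R^2$}\\
&D_r(x),\ \B_r(p)&&\text{disks in $\R^2$, balls in $\R^{2+n}$}\\
&Z=Z(T)&&\text{the closed set where the density $\Theta(T,\cdot)$ is at least $q/2$}\\
&\AQ,\ \SQ&&\text{classical and special $Q$-points of $\R^n$ \cite{DS1,DHMS1}}\\
&\boldsymbol\eta\circ u,\ u\oplus v,\ u\ominus v&&\text{the average of $u$, and its translates by a single-valued $v$}\\
&\mathbf G_f&&\text{the graph current of a multi-valued map $f$}\\
&(t,\theta)&&\text{logarithmic coordinates, $x=e^{-t+i\theta}$}
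\end{align*}

\part{Minimizers over sectors}

\section{Preliminaries}

\subsection{Minimizers over plane domains}
A \emph{minimizer} is a current as in Theorem \ref{t:global}. We may assume $n\ge2$, by enlarging the ambient space. All statements are local, so we fix $\Lambda$ with $\|T\|(\B_r(p))\le\Lambda r^2$ for all balls considered. Constants may depend on $q,n,\Lambda$.

Minimizers are stationary varifolds. A sequence of them subconverges to a minimizer, with convergence of masses and of supports \cite{DHMS2}. A relatively open and closed subset of $\spt T$, or of $\spt T$ minus a point, carries a minimizer. Outside $Z$, $T$ is an area-minimizing integral cycle \cite[Proposition 2.7]{DMS}. For such cycles we use \emph{Chang's theorem} \cite{Ch,DSS}: near any point, the cycle is a finite sum of multiples of branched minimal disks, which are embedded and disjoint away from that point.

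\begin{definition}
$T$ is a minimizer \emph{over} an open set $O\subset\R^2$ if it is a minimizer in $O\times\R^n$ and $\mathbf p$ is proper on its support. It is \emph{integral} if $Z=\emptyset$. We set
\[
T(x)=\{y:(x,y)\in\spt T\},\qquad s(x)=\diam T(x).
\]
The function $s$ is upper semicontinuous. We call $T$ \emph{$\eps$-flat} over $D_r(x)$ if its support over this disk lies in a slab $\{|y-y_0|\le\eps r\}$.
\end{definition}

Suppose $\eps$ is small and the support meets the cylinder over $D_{r/2}(x)$. By compactness, the mass ratios over smaller disks are close to an integer $Q\in[1,q/2]$, and $\mathbf p_\sharp T$ has coefficient $\pm Q$. We call $Q$ the \emph{multiplicity}. If $Q<q/2$, then $T$ is integral over smaller disks. We let $\mathcal Y=\AQ$ if $T$ is integral, and $\mathcal Y=\SQ$ otherwise. Both spaces are bi-Lipschitz to Lipschitz retracts of a Euclidean space, and Lipschitz graphs with values in them are cycles mod$(q)$ \cite{DS1,DS2,DHMS1}.

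\begin{theorem}[{\cite[Theorem 2.4]{DS3}, \cite[Theorems 15.1, 16.1]{DHMS2}}]\label{t:almgren}
There are $\eps_0,\gamma_0\in(0,1)$ with the following property. Let $T$ be $\eps_0$-flat over $D_{16r}$ with multiplicity $Q$, and let $E=r^{-2}\int_{D_{8r}\times\R^n}|\mathbf p_T-\mathbf p|^2d\|T\|$, where $\mathbf p_T$ projects onto the tangent plane. Then there is $f:D_r\to\mathcal Y$ with $\Lip f\le CE^{\gamma_0}$ such that $T=\mathbf G_f$ over the complement of a set $F$, and
\[
|F|+\|T\|(F\times\R^n)\le Cr^2E^{1+\gamma_0}.
\]
\end{theorem}

\subsection{Open books}
A minimizing cone with one-dimensional spine has density $q/2$ along the spine. Its pages have multiplicities less than $q/2$, with sum $q$. They are balanced and all induce the same orientation on the spine \cite[Proposition 2.3]{DMS}. An \emph{open book} is any union of at most $q$ half-planes with a common boundary line through $0$. As in \cite{DMS}, $\mathbb E$ is the two-sided $L^2$ height excess between $T$ and a book $\Sb$ in $\B_1$, and $\mathbf E^p$ is the least $L^2$ height excess of $T$ from a plane through $0$.

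\begin{theorem}[\cite{DMS}]\label{t:book}
There are $\eps_0,\beta>0$ with the following property. Suppose that $\Theta(T,0)\ge q/2$, that $\|T\|(\B_1)\le(\frac q2+\frac14)\pi$, and that $\mathbb E\le\eps^2\mathbf E^p$ for a non-planar open book $\Sb$ and some $\eps\le\eps_0$. Then $0$ is a book point with a unique tangent cone, supported on a book $\Sb_0$, and:
\begin{itemize}
\item[(a)] $\Sb_0$ and $\Sb$ are within $C\mathbb E^{1/2}$ in $\B_1$, and their spines are within $C\eps$;
\item[(b)] $\spt T\cap\B_\rho$ lies within $C\mathbb E^{1/4}\rho^{1+\beta}$ of $\Sb_0$ for $\rho\le\frac12$;
\item[(c)] $Z\cap\B_{1/2}$ lies in a cone about the spine of $\Sb$ whose aperture tends to $0$ with $\eps$, and near $0$ the set $Z$ is a $C^{1,\beta}$ curve tangent to the spine of $\Sb_0$.
\end{itemize}
\end{theorem}

This is \cite[Theorem 2.6]{DMS}, iterated at the origin as in Section 9 there, together with Theorems 1.2 and 3.1 of that paper. The monotonicity formula turns the $L^2$ decay into (b).

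\begin{corollary}\label{c:book}
Suppose $T_j$ converges in $\B_4$ to a cone with one-dimensional spine $V$. For large $j$, $Z(T_j)\cap\B_1$ is a $C^1$ graph over a segment of $V$, tending to $V$ in $C^1$. Theorem \ref{t:book} applies at each of its points, with $\mathbb E\to0$.
\end{corollary}

Indeed, $Z(T_j)$ approaches $V$ and is nonempty by \cite[Theorem 3.1]{DMS}. It is a closed curve-like set in the precise sense of (c): a relatively closed $C^1$ submanifold with tangents close to $V$. The cone property in (c) excludes a second component.

By \cite{AA}, the link of a two-dimensional minimizing cone is a finite union of geodesic arcs. Hence each component of the link is either a great circle of multiplicity at most $q/2$, or a graph whose vertices are book points and whose edges have multiplicity less than $q/2$. No edge is a loop, because of the orientations at a vertex. So every edge is shorter than $2\pi$.

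\subsection{Dirichlet minimizers}
All Dirichlet minimizers $w$ below have zero average, so $|w|$ and $\diam w$ are comparable. A \emph{zero} is a point where $w=Q\cur0$. We use continuity, compactness with convergence of energies, and monotonicity of the frequency \cite{DS1,DHMS1}. An $\SQ$-minimizer is locally an $\AQ$-minimizer wherever its sign does not change. In the plane, an $\AQ$-minimizer has a discrete singular set, and off this set it consists of harmonic sheets which are disjoint or identical \cite[Theorem 0.12]{DS1}. In particular $|w|$ and $\diam w$ are subharmonic, and the zeros of a nontrivial $\AQ$-minimizer are isolated.

\begin{lemma}\label{l:plane}
Let $w$ be a nontrivial $\SQ$-minimizer on $\R^2$.
\begin{itemize}
\item[(a)] If $w$ is homogeneous of degree $I$, then $I\in\frac1{Q!}\mathbb N$. Either $w$ is an $\AQ$-minimizer with no zero except $0$, or $I\in\mathbb N$ and the zero set consists of $2I$ equally spaced rays. In the second case $w=\sum_i\cur{r^I|\sin I(\theta-\theta_0)|\,v_i}$ between consecutive rays; if $I=1$ we call $w$ a \emph{linear book}.
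\item[(b)] If $|w|\le C(1+|x|)^{1+\nu}$ with $\nu<1/Q!$, then $w$ is an $\AQ$-minimizer or a translate of a linear book.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is known (see \cite[Theorem 4.1]{SSS}); here is the argument. If $w$ has one sign, its singular set lies in $\{0\}$ and its sheets are harmonic on covers of degree at most $Q$. Otherwise there is a zero ray, and the zero set has empty interior by frequency monotonicity. On a complementary sector the sheets are multiples of $r^I\sin I(\theta-\theta_0)$, so the sector has angle $\pi/I$. The sign changes across each ray, since an $\AQ$-minimizer has no line of zeros. Thus the number $2I$ of rays is even.

In (b), the frequency at infinity is at most $1$ by (a). If $w$ changes sign, it has a non-isolated zero. Some tangent map there has a zero ray, so the frequency at that point is at least $1$. Hence $w$ is homogeneous of degree $1$ about that point.
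\end{proof}

Write $\zeta=a+ib$. Let $\mathscr H$ be the class of local $\AQ$-minimizers in $\{b>0\}$ which extend continuously by zero to $\{b=0\}$.

\begin{lemma}\label{l:half}
Let $w\in\mathscr H$.
\begin{itemize}
\item[(a)] If $w$ has polynomial growth, then $w=\sum_i\cur{b\,v_i}$ with constant vectors $v_i$.
\item[(b)] If $|w|\le Ce^{a+\sqrt b}$, then $w\equiv Q\cur0$.
\end{itemize}
\end{lemma}

\begin{proof}
By subharmonicity $|w|\le Cb$ locally. By Caccioppoli's inequality, the mean of $|Dw|^2$ on $D_{b/2}(\zeta)$ is locally bounded. So $w$ has finite energy up to the boundary, and is minimizing up to the boundary by \cite[Lemma 7.3]{DMS}. Its even reflection therefore satisfies the outer and inner variation formulas, and the frequency at $0$ is monotone. The same bounds make locally bounded sequences in $\mathscr H$ precompact, with convergence of energies.

A nontrivial homogeneous element of degree $I$ has no interior singular point, so its distinct sheets $r^I\sin(I\theta)v_i$ are disjoint. They all vanish at $\theta=\pi/I$, so $I=1$. Under polynomial growth the frequency thus equals $1$ both at $0$ and at infinity. This proves (a).

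For (b), suppose $w$ is nontrivial and reflect it evenly. By the inner variation formula, the Hopf differential $\Phi=|w_a|^2-|w_b|^2-2i\,w_a\cdot w_b$ is entire. It is real on the real axis, and $|e^{-2\zeta}\Phi|\le Ce^{2\sqrt{|b|}}$. By Phragm\'en--Lindel\"of, $\Phi=-ce^{2\zeta}$ with $c\in\R$. A tangent map at $0$ is linear as in (a) and has nonzero Hopf differential, so $c\ne0$.

Put $v=e^{-a}w$. Average over longer and longer intervals in $a$ and pass to a weak limit, denoted $\langle\cdot\rangle$. This gives measures in the variable $b$:
\[
h=\langle|v|^2\rangle,\qquad X=\langle|v_a|^2\rangle,\qquad Y=\langle|v_b|^2\rangle,\qquad P=\langle v_a\cdot v_b\rangle.
\]
The formula for $\Phi$ and the identity $\Delta|w|^2=2|Dw|^2$ give
\[
X+h-Y=-c\cos2b,\qquad 2P+h'=c\sin2b,\qquad h''+4h=2(X+h+Y).
\]
Let $F=h-c\sin^2b$. Then $F''=4X\ge0$, $F'=-2P$ and $Y=X+F+c\cos^2b$. Also $F=O(b^2)$ at $0$, so $F\ge0$. Put $G=F+|c|$. The inequality $P^2\le XY$ for the absolutely continuous parts gives
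\[
(G')^2\le G''(G+G''/4)\quad\text{a.e.}
\]
Hence $k=G'/G$ satisfies $G''/G\ge k^2-k^4/4$, that is, $k'\ge-k^4/4$. The singular part of $G''$ has the favorable sign. If $k>0$ somewhere, then $k\ge c'b^{-1/3}$ for large $b$, so $\log G\ge c'b^{2/3}$. This contradicts $h\le Ce^{2\sqrt{|b|}}$. Thus $X=0$.

Consequently some sequence $e^{-a_j}w(\cdot+a_j)$ converges to an element of $\mathscr H$ of the form $e^af(b)$. It has Hopf differential $\Phi$, so it is nontrivial. Its singular set is discrete and invariant under horizontal translations, hence empty. Its distinct sheets are then disjoint maps $e^a\sin b\;v_i$. But they all meet at $b=\pi$, a contradiction.
\end{proof}

\section{Linearization}\label{s:lin}

\subsection{Approximation around a minimal graph}
Let $\varphi$ solve the minimal surface system on a disk, with $|D\varphi|$ and $\|D^2\varphi\|_{C^2}$ small. Put $g=I+D\varphi^TD\varphi$ and $\mathsf m=(I+D\varphi D\varphi^T)^{-1/2}$. For a Lipschitz $\mathcal Y$-valued map $f$ put $u=\mathsf m(f\ominus\varphi)$. Then
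\begin{equation}\label{e:taylor}
\M(\mathbf G_f)=Q\,\M(\mathbf G_\varphi)+\tfrac12\J(u)+\text{(boundary terms)}+O\Big(\int|u|^3+|Du|^3\Big),
\end{equation}
where
\begin{equation}\label{e:J}
\J(u)=\int|\nabla u|_g^2\,dv_g+\int\sum_i\big(\mathbf b[u_i,Du_i]+\mathbf c[u_i,u_i]\big)\,dx.
\end{equation}
Here $\mathbf b(x),\mathbf c(x)$ are bilinear forms with $C^2$ norms at most $C\|D^2\varphi\|_{C^2}$.

To see this, perturb an orthonormal tangent frame of the graph of $\varphi$ by $V=V^\top+V^\perp$. The area element is multiplied by
\[
1+\operatorname{tr}V^\top+\det V^\top+\tfrac12|V^\perp|^2+O(|V|^3).
\]
The linear term integrates to a boundary term because $\varphi$ is minimal. The determinant is a combination of minors of $D(f_i-\varphi)$ with coefficients depending on $D\varphi$. By Stokes' theorem on the graph \cite{DS2}, it contributes a boundary term and lower order terms. Finally $|(0,y)^\perp|=|\mathsf my|$.

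Below, $\gamma>0$ is an exponent depending only on $q,n$, which we may decrease finitely many times.

\begin{definition}
A pair $(\varphi,u)$ as above is a \emph{$\sigma$-approximation} of $T$ over a disk $D$ if the following hold for $f=\mathsf m^{-1}u\oplus\varphi$.
\begin{itemize}
\item[(A1)] $|u|\le C\sigma$, $\Lip u\le\sigma^\gamma$, $|\boldsymbol\eta\circ u|\le\sigma^{1+\gamma}$ and $\int|Du|^2\le\sigma^{2-\gamma/4}$.
\item[(A2)] $T=\mathbf G_f$ over $D\setminus F$, where $|F|+\|T\|(F\times\R^n)\le\sigma^{2+\gamma}$. For every $x\in D$, the sets $T(x)$ and $\spt f(x)$ are within Hausdorff distance $\sigma^{1+\gamma}$.
\item[(A3)] $\J(u)\le\J(v)+C\int(|v|^3+|Dv|^3)+\sigma^{2+\gamma/2}$ for every Lipschitz $\mathcal Y$-valued $v$ with $v=u$ on $\partial D$.
\end{itemize}
\end{definition}

In particular $|u|\le Cs+C\sigma^{1+\gamma}$ and $s\le C|u|+C\sigma^{1+\gamma}$ at every point. Let $D^\mu$ denote the $\mu$-neighborhood of $D$.

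\begin{proposition}\label{p:approx}
There are $K,\eps_0>0$ with the following property. Let $D$ be a closed disk of radius at most $1$. Let $T$ be a minimizer over $D^1$ with multiplicity $Q$, whose support lies within $\kappa$ of the graph of an affine map $\ell$, with $\kappa+|D\ell|\le\eps_0$. Suppose $0<\sigma\le\kappa$ and
\begin{equation}\label{e:hyp}
\sup_{D^\mu}s\le\kappa\mu^K+\sigma\qquad\text{for }0<\mu\le1.
\end{equation}
Then $T$ has a $\sigma$-approximation over $D$ with $\|\varphi-\ell\|_{C^4}\le C\kappa$.
\end{proposition}

\begin{proof}
In Steps 1 and 2 we are given a minimal graph $M$ of a map $\varphi$ on $D^\mu$, with $\|\varphi-\ell\|_{C^4}\le C\eps_0$. We assume that $\spt T$ lies within $e$ of $M$, where $e\le\min\{\mu^K,4\eps_0\}$. The exponent $K$ is chosen last, so a gain $e^\gamma$ absorbs any fixed power of $1/\mu$.

\emph{Step 1: a Lipschitz approximation.} Let $\vartheta(p)$ be the distance between the tangent projections of $T$ at $p$ and of $M$ at the nearest point. Since $M$ is minimal, the trace of the Hessian of $\frac12\dist_M^2$ on the tangent plane of $T$ is at least $\frac14\vartheta^2-Ce^2$. Testing stationarity with $\chi^2\nabla(\frac12\dist_M^2)$ for a cutoff $\chi$ gives
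\[
\int_{D^{3\mu/4}\times\R^n}\vartheta^2\,d\|T\|\le C\mu^{-2}e^2.
\]
Cover $D^{\mu/2}$ by disks $L$ of radius $l=e^{1-\gamma_0/4}$, with bounded overlap. Let $\vartheta_L$ be $l^{-2}\int\vartheta^2d\|T\|$ over a fixed dilate of $L$. The same test gives $\vartheta_L\le C(e/l)^2=Ce^{\gamma_0/2}$, and $\sum_Ll^2\vartheta_L\le C\mu^{-2}e^2$.

Apply Theorem \ref{t:almgren} relative to the tangent plane of $M$ over the center of $L$. The excess there is at most $C(l^2+\vartheta_L)$. Rewrite the result as a graph $f_L$ over the horizontal plane \cite[Proposition 5.2]{DS2}. Then $\Lip(f_L\ominus\varphi)\le e^\gamma$. The total measure and mass of the exceptional sets is at most
\[
C\sum_Ll^2(l^2+\vartheta_L)^{1+\gamma_0}\le Cl^{2+2\gamma_0}+C\mu^{-2}e^{2+\gamma_0^2/2}\le e^{2+\gamma}.
\]
Off their union, neighboring $f_L$ agree, since they equal the slices of $T$. They define a map $f$ with $\Lip(f\ominus\varphi)\le Ce^\gamma+Ce/l$. Extend it to $D^{\mu/2}$. After decreasing $\gamma$, the map $u=\mathsf m(f\ominus\varphi)$ satisfies
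\[
|u|\le Ce,\qquad\Lip u\le e^\gamma,\qquad\int|Du|^2\le C\mu^{-2}e^2.
\]

By monotonicity, a ball of radius $r=Ce^{1+\gamma/2}$ centered on $\spt T$ carries more mass than the exceptional set. So it meets the graph of $f$, and $T(x)$ lies within $Cr$ of $\spt f(x)$. Conversely, group the points of $f(x)$ into clusters of diameter at most $Cr$, at mutual distances much larger than $r$. Over $D_r(x)$ the current splits accordingly. Each part has degree $\pm Q'$ with $1\le Q'\le Q$, so it meets the fiber over $x$. This proves (A2) with $e$ in place of $\sigma$.

If $\tilde f=f$ on the boundary, then $\mathbf G_{\tilde f}-\mathbf G_f$ is a compactly supported cycle. Comparing $T$ with $T+\mathbf G_{\tilde f}-\mathbf G_f$ gives
\begin{equation}\label{e:almost}
\M(\mathbf G_f)\le\M(\mathbf G_{\tilde f})+Ce^{2+\gamma}.
\end{equation}
By \eqref{e:taylor}, this yields (A3).

\emph{Step 2: correcting the average.} Let $\bar u=\boldsymbol\eta\circ u$, so that $\J(u)=\J(u\ominus\bar u)+Q\J(\bar u)$. Let $v$ minimize $\J$ among single-valued maps with the boundary values of $\bar u$. Since $\J$ is a small perturbation of the Dirichlet energy, the $L^3$ estimate gives $\|v\|_{W^{1,3}}^3\le e^{2+\gamma}$. Using smooth approximations of $v-\bar u$, test (A3) with $u\oplus(v-\bar u)$. We obtain $\|D(\bar u-v)\|_{L^2}^2\le Ce^{2+\gamma}$. Interpolating with the $L^3$ bound, at an exponent slightly above $2$, gives $\|\bar u-v\|_{L^\infty}\le e^{1+\gamma}$ for a smaller $\gamma$.

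The map $\mathsf m^{-1}v$ solves the linearized minimal surface system and has size $Ce$. Interior estimates and the implicit function theorem give a solution $\varphi'$ of the minimal surface system on $D^{\mu/4}$ with $\|\varphi'-\varphi-\mathsf m^{-1}v\|_{C^4}\le C\mu^{-C}e^2$. Thus, over $D^{\mu/4}$,
\begin{equation}\label{e:newton}
\|\varphi'-\varphi\|_{C^4}\le C\mu^{-C}e,\quad|\boldsymbol\eta\circ f-\varphi'|\le Ce^{1+\gamma},\quad|y-\varphi'(x)|\le s(x)+Ce^{1+\gamma}\ \text{ on }\spt T.
\end{equation}

\emph{Step 3: iteration.} Put $\mu_j=4^{-j}$, $e_j=2(\kappa\mu_j^K+\sigma)$ and $\varphi_0=\ell$. As long as $\sigma\le\kappa\mu_j^K$, Steps 1 and 2 apply to $(\varphi_j,\mu_j,e_j)$ and produce $\varphi_{j+1}$. By \eqref{e:hyp} and \eqref{e:newton}, the support over $D^{\mu_{j+1}}$ is within $e_{j+1}$ of $\varphi_{j+1}$, provided $\eps_0$ is small. Also $\sum_j\mu_j^{-C}e_j\le C\kappa$. At the last admissible index, $e_j\le C\sigma$. Take the corresponding $f$ and $\varphi=\varphi_{j+1}$, and expand \eqref{e:almost} around this $\varphi$.
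\end{proof}

We record three consequences. First, if $s\equiv0$ for a flat minimizer, then its support is a minimal graph; let $\sigma\downarrow0$. Second, the maps $f$ of two $\sigma$-approximations agree off a set of measure $2\sigma^{2+\gamma}$. Hence, on their common domain,
\begin{equation}\label{e:centers}
|\varphi-\tilde\varphi|\le C\sigma^{1+\gamma/2}.
\end{equation}
Third, put $G=\sum_i\nabla u_i^T\nabla u_i$ and $J=\frac12\nabla|u|^2$. Test (A3) with outer and inner variations of size $\sigma^{3\gamma/8}$. With $\mathcal E=C\sigma^{2+\gamma/8}$ and $R=|u||\nabla u|+|u|^2$, we get
\begin{align}
\Big|\int\psi|\nabla u|^2+\nabla\psi\cdot J\Big|&\le C\kappa\int\big(|\psi|R+|\nabla\psi||u|^2\big)+\mathcal E\|\psi\|_{C^1},\label{e:outer}\\
\Big|\int|\nabla u|^2\dv X-2\nabla X:G\Big|&\le C\kappa\int\big(|X|+|\nabla X|\big)R+\mathcal E\|X\|_{C^1}\label{e:inner}
\end{align}
for compactly supported $\psi$ and $X$. All operations here refer to the metric $g$. The main part of $\J$ is conformally invariant. So these inequalities also hold in logarithmic coordinates, with $g$ divided by the conformal factor and $\mathcal E$ multiplied by a power of that factor.

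\subsection{Blow-ups}

\begin{proposition}\label{p:blowup}
Let $T_j$ be minimizers over $O$ with multiplicity $Q$, whose supports converge locally uniformly to a horizontal plane. Suppose $\sigma_j\to0$ and $s_j/\sigma_j$ is locally bounded. Along a subsequence there are maps $y_j$ and a Dirichlet minimizer $w$ such that
\[
\sigma_j^{-1}\big(T_j(x)-y_j(x)\big)\to\spt w(x)\quad\text{locally uniformly.}
\]
In particular $s_j/\sigma_j\to\diam w$ locally uniformly. Moreover:
\begin{itemize}
\item[(a)] $w$ is an $\AQ$-minimizer on any open set over which the $T_j$ are integral;
\item[(b)] if $\Theta(T_j,p_j)\ge Q$ and $\mathbf p(p_j)\to x\in O$, then $x$ is a zero of $w$;
\item[(c)] for $C\sigma_j$-approximations $u_j$, with any fixed $\gamma>0$, the tensors $G$ of $u_j/\sigma_j$ converge as distributions to that of $w$.
\end{itemize}
\end{proposition}

\begin{proof}
On a small disk take $C\sigma_j$-approximations and put $U_j=u_j/\sigma_j$. By \eqref{e:outer} their energies are locally bounded. In a disk $D_r$, replace $U_j$ by the cone extension of its boundary values, formed in the Euclidean embedding of $\mathcal Y$ and retracted. Then (A3) gives
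\[
\int_{D_r}|DU_j|^2\le Cr\int_{\partial D_r}|DU_j|^2+Cr^2+C\sigma_j^{\gamma/2}.
\]
Hence $\int_{D_r}|DU_j|^2\le Cr^{2\alpha}+C\sigma_j^{\gamma/2}$ for some $\alpha>0$. Use Morrey's dyadic argument down to the radius $\sigma_j^2$, and the Lipschitz bound below it. This bounds the oscillation on $D_r$ by $Cr^\alpha+C\sigma_j^{\gamma/4}|\log\sigma_j|$. So a subsequence converges uniformly to a continuous map $w$ with zero average.

Let $v$ be a competitor for $w$, and let $\tilde v$ be a Lipschitz approximation of it in $W^{1,2}$. Interpolate between $\tilde v$ and $U_j$, using the embedding, in an annulus on which $v=w$ and the energies of $w$ and $U_j$ are small. The cubic term in (A3) is $o(\sigma_j^2)$ for the resulting competitor. Therefore $\limsup\int|DU_j|^2\le\int|Dv|^2$. So $w$ is minimizing and the energies converge. The energy in each fixed direction is lower semicontinuous, so (c) follows.

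By (A2) the fibers converge. By \eqref{e:centers} the local limits agree, and the local maps $\varphi$ can be glued to $y_j$. Claim (a) follows by taking $\mathcal Y=\AQ$.

For (b), suppose $w(x)\ne Q\cur0$. For small $c$, the ball $\B_{c\sigma_j}(p_j)$ meets at most $Q-1$ sheets of $f_j$. By (A1) and (A2) its mass ratio is at most $Q-1+o(1)$. This contradicts monotonicity.
\end{proof}

We call $w$ a \emph{blow-up}. By conformal invariance and Koebe's theorem, we may take blow-ups in any conformal coordinate on the base.

\section{Unique continuation}\label{s:uc}

\subsection{A Carleman estimate}
Let $\Sigma$ be a point of the plane or a circle $\{t=t_*\}$ of the cylinder, let $\zeta_*\in\Sigma$, and let $\mathcal R$ be the $\lambda$-neighborhood of $\Sigma$.

\begin{lemma}\label{l:carleman}
For each $c_0>0$ there are $c,C>0$ with the following property. Let $u$ satisfy \eqref{e:outer} and \eqref{e:inner} on $\mathcal R$, for a metric with $|g-I|\le c$ and $\|Dg\|_{C^1}\le C\kappa$. Suppose $|u|\le c_0^{-1}s_*e^{\phi_0}$, where $\phi_0=0$ on $\Sigma$ and
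\[
\tfrac12A\le|D\phi_0|\le2A,\qquad\Delta\phi_0\le-c_0H,\qquad|D^2\phi_0|+|D^3\phi_0|\le H/c_0.
\]
Suppose also that $H\le2A$, and that $1/A$, $\kappa A/H$, $1/(A\lambda)$ and $H\lambda/A$ are at most $c$. Then
\[
H\int_{D_{1/A}(\zeta_*)}|u|^2\le CA^2\big(s_*^2|\mathcal R|e^{-cH\lambda^2}+\mathcal Ee^{CA\lambda}\big).
\]
\end{lemma}

\begin{proof}
Put $\phi=\phi_0+\frac{c_0}8H\dist(\cdot,\Sigma)^2$. With slightly worse constants, $\phi$ satisfies the same bounds as $\phi_0$, also for covariant derivatives. Let $\chi$ be a cutoff equal to $1$ within $\lambda/2$ of $\Sigma$, and let $E=\chi^2e^{-2\phi}$ and $\xi=\nabla\phi$. Use the orthonormal frame with $e_1=\xi/|\xi|$, and denote derivatives in it by subscripts. Put $k=\phi_{22}-\phi_{11}$ and $z=u_1-|\xi|u$. Sums over the sheets are understood.

Take $X=E\xi$ in \eqref{e:inner} and $\psi=E(2|\xi|^2+k)$ in \eqref{e:outer}. Add the two expressions and subtract $2\int\dv(E|\xi|^2|u|^2\xi)=0$. Apart from terms containing $\nabla\chi$, the result is
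\begin{equation}\label{e:carl}
\int E\Big[4|\xi|^2|z|^2-2|\xi|^2\Delta\phi\,|u|^2+2k\,z\cdot u_1-4\phi_{12}\,z\cdot u_2+4|\xi|\phi_{11}\,z\cdot u+\nabla k\cdot J\Big].
\end{equation}
Taking $\psi=E$ in \eqref{e:outer} gives $\int E|\nabla u|^2\le CA^2\int E|u|^2$, up to cutoff terms and errors containing $\mathcal E$. Also $|\nabla k|\le CH$.

So the last four terms of \eqref{e:carl} are bounded by $\int E|\xi|^2|z|^2+C(H^2+HA)\int E|u|^2$. The errors in \eqref{e:outer} and \eqref{e:inner} containing $\kappa$ are at most $C\kappa A^3\int E|u|^2$. The first two terms of \eqref{e:carl} absorb all of these, and we obtain
\[
HA^2\int E|u|^2\le CA^2\int_{\{\nabla\chi\ne0\}}e^{-2\phi}\big(|\nabla u|^2+A^2|u|^2\big)+C\mathcal EA^3e^{CA\lambda}.
\]
A second use of \eqref{e:outer} removes $|\nabla u|^2$ on the right, at the cost of enlarging the shell to $\{\dist(\cdot,\Sigma)\ge\lambda/4\}$. There $e^{-2\phi}|u|^2\le Cs_*^2e^{-cH\lambda^2}$.
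\end{proof}

\subsection{Choice of a contact point}

\begin{lemma}\label{l:select}
Let $0\le s\le1$ be a function on a subset of $\{t\ge t_0\}$. Suppose $s=O(e^{-Nt})$ for every $N$, and that $s>0$ at points with arbitrarily large $t$. Let $\Psi$ be bounded for bounded $t$, with $\Psi/t\to1$, and let $\omega\ge0$ be bounded. Suppose that
\[
m(\tau)=\max\big(\log s+\tau\Psi-\sqrt\tau\,\omega\big)
\]
is attained for every $\tau\ge1$. Then there are $\tau\to\infty$ and maximum points $x_*$ such that $t_*=t(x_*)\to\infty$ and:
\begin{itemize}
\item[(a)] $\log s(x_*)\le-c\,t_*\tau^{9/10}$;
\item[(b)] $s(x)\le C_N(\mu e^{-t(x)})^N$ for every $N$, whenever $\tau^{-1}\le\mu\le1$ and $\Psi(x)\ge\Psi(x_*)-\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $h(\tau)=m(\tau)/\tau$ is continuous and tends to infinity. Fix $\tau_0$ beyond which $h\ge1$. Choose arbitrarily large $\tau$ at which $\log h(\tau)+\tau^{-1/10}$ equals its maximum over $[\tau_0,\tau]$. Since $\Psi_*:=\Psi(x_*)\ge h(\tau)$, we have $t_*\to\infty$. Moreover
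\[
h(\tau')\le\Psi_*(1-c\tau'^{-1/10})\qquad\text{for }\tau_0\le\tau'\le\tau/2.
\]
If $\Psi(x)\ge\Psi_*-\mu$, the definition of $m(\tau')$ gives
\[
\log s(x)\le\tau'\mu-c\Psi_*\tau'^{9/10}+C\sqrt{\tau'}.
\]
Taking $x=x_*$, $\mu=0$ and $\tau'=\tau/2$ gives (a). Taking $\tau'=1/(2\mu)$ gives $s(x)\le C_N\mu^{2N}$; for $\mu\ge1/(2\tau_0)$ this bound is trivial. Its geometric mean with $s\le C_Ne^{-2Nt}$ is (b).
\end{proof}

\begin{proposition}\label{p:finite-flat}
Let $T$ be a minimizer over a neighborhood of $0$, with $T(0)=\{0\}$, whose rescalings at the origin converge to $Q\cur{\R^2\times\{0\}}$. If $s=O(|x|^N)$ for all $N$, then $s\equiv0$ near $0$.
\end{proposition}

\begin{proof}
Work at a fixed small scale and apply Proposition \ref{p:approx} with $D=\overline{D}_r$ and $\sigma=r^K$. It shows that the support over $D_r$ is within $Cr^2$ of an affine graph. Comparing consecutive dyadic radii and using the horizontal tangent plane, we get $|y|\le C|x|^2$ on $\spt T$.

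Suppose the claim fails. Apply Lemma \ref{l:select} with $\Psi=t-t^{9/10}$ and $\omega=0$. Then $s\le s_*e^{\phi_0}$, where $s_*=s(x_*)$ and $\phi_0=-\tau(\Psi-\Psi_*)$. Put
\[
A=\tau,\qquad H=\tau t_*^{-11/10},\qquad\lambda=H^{-1/2}(\tau t_*)^{1/100},\qquad r_0=e^{-t_*/2}.
\]
Then $\lambda=o(t_*)$. By Lemma \ref{l:select}(a),
\begin{equation}\label{e:tiny}
A\lambda+\log A+|\log r_0|=o(|\log s_*|).
\end{equation}

Use $r_0$ as unit of length. We apply Proposition \ref{p:approx} with $D=\{t\ge t_*-\lambda\}$, $\kappa=Cr_0$ and $\sigma=s_*e^{CA\lambda}/r_0$, and must check \eqref{e:hyp}. For $\mu\ge r_0^2$ it follows from the infinite order of vanishing. For $\mu\le r_0^2$, the set $D^\mu$ lies in $\{t\ge t_*-\lambda-\sqrt\mu\}$. If $\sqrt\mu\le\lambda$ we use $s\le s_*e^{\phi_0}$, and otherwise Lemma \ref{l:select}(b).

By \eqref{e:tiny}, the superlinear errors in (A1) and (A2) are negligible. So $|u|\le C(s_*/r_0)e^{\phi_0}$ on $\mathcal R=\{|t-t_*|<\lambda\}$. Proposition \ref{p:blowup}, applied at the scale $1/A$ around $x_*$, shows that $s\ge s_*/2$ on a disk of radius $c/A$ in logarithmic coordinates. Since $\kappa A/H\to0$, Lemma \ref{l:carleman} applies. Dividing its conclusion by $(s_*/r_0)^2$ gives
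\[
cHA^{-2}\le CA^2\big(\lambda e^{-c(\tau t_*)^{1/50}}+s_*^{\gamma/16}\big).
\]
This is false for large $\tau$.
\end{proof}

For finite orders of vanishing we use the following form of the classical argument of P\'olya peaks.

\begin{remark}\label{r:peaks}
Let $f$ be upper semicontinuous on $[t_0,\infty)$, with $I=\liminf_{t\to\infty}(-f(t)/t)$ finite. Fix $\nu>0$. For given $t$, let $t'$ maximize $f(t')+It'-\nu|t'-t|$. Then
\begin{equation}\label{e:peak}
f(t'')\le f(t')-I(t''-t')+\nu|t''-t'|\qquad\text{for all }t''\ge t_0.
\end{equation}
Moreover $t'\to\infty$ as $t\to\infty$. Otherwise $f(t'')+(I+\nu)t''$ would be bounded above, contrary to the definition of $I$.
\end{remark}

\section{Separation of sheets over a sector}\label{s:sector}

\begin{assumption}\label{a:sector}
$\Omega=\{e^{-t+i\theta}:t>t_0,\ \theta_1(t)<\theta<\theta_2(t)\}$, where $\theta_1,\theta_2$ are $C^1$, $\theta_i'\to0$, and $\theta_2-\theta_1$ has a limit in $(0,2\pi)$. The current $T$ is an integral minimizer over $\Omega$, with multiplicity $Q$. For $x$ near $0$ and $d=\dist(x,\partial\Omega)$, the following hold over $D_{d/2}(x)$:
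\begin{itemize}
\item[(i)] $T$ is $\eps(|x|)$-flat, where $\eps(r)\downarrow0$ as $r\downarrow0$;
\item[(ii)] $\spt T$ lies within vertical distance $C_0d\,(d/|x|)^{\beta_0}$ of the union of at most $q$ affine graphs, for fixed $C_0$ and $\beta_0\in(0,1]$.
\end{itemize}
\end{assumption}

Let $\zeta=a+ib$ map $\Omega$ conformally onto $\{b>0\}$, with the vertex sent to $0$. Near the vertex, $\Omega$ can be straightened to a half-disk by a quasiconformal map preserving $|x|$. Since quasiconformal maps are H\"older continuous, $|x|$ and $|\zeta|$ are bounded by powers of each other. For the same reason $s\le Cd\le Cb^{\alpha_0}$ for some $\alpha_0\in(0,1)$. Put $S(\rho)=\sup_{|\zeta|\le\rho}s$.

\begin{theorem}\label{t:sector}
Under Assumption \ref{a:sector}:
\begin{itemize}
\item[(a)] either $s\equiv0$ near the vertex, or $\liminf_{\rho\to0}\log S(\rho)/\log\rho\le1$;
\item[(b)] near the vertex, $T$ is a finite sum of positive multiples of pairwise disjoint minimal graphs over $\Omega$.
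\end{itemize}
\end{theorem}

Part (a) is the Hopf lemma mentioned in the abstract.

\subsection{Decay at the sides}
A \emph{boundary chart} is a similar image of the coordinates $(t,\theta)$ or $\zeta$ in which $\Omega\cap D_1$ becomes $\{b>\psi(a)\}\cap D_1$, with $\psi(0)=0$. If the chart covers only points close to the vertex, then $\eps$ and $\Lip\psi$ are small. Put $h=b-\psi(a)$.

\begin{lemma}\label{l:dirichlet}
In boundary charts close enough to the vertex, $s\le Ch^{15/16}\sup_{D_1}s$ on $D_{1/2}$.
\end{lemma}

\begin{proof}
For $\mu\in(0,1]$ put $B(h)=h^{15/16}+\mu h^{\alpha_0/2}$. Since $s\le Ch^{\alpha_0}$, the function $(1-|\zeta|)s/B(h)$ attains its maximum at an interior point $\zeta_0$. We claim that $h(\zeta_0)\ge c(1-|\zeta_0|)$ whenever the maximum is positive, with $c$ independent of $\mu$ and of the chart. The maximum is then at most $C\sup s$, and we conclude by letting $\mu\to0$.

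If the claim fails along a sequence of charts approaching the vertex, blow up on $D_{h(\zeta_0)/2}(\zeta_0)$, normalizing by $s(\zeta_0)$. We get an $\AQ$-minimizer on $D_{1/2}(i)$ with
\[
\diam w\le\vartheta b^{15/16}+(1-\vartheta)b^{\alpha_0/2}
\]
for some $\vartheta\in[0,1]$, and equality at the center. The left side is subharmonic and the right side is strictly superharmonic. This is impossible.
\end{proof}

\subsection{Finite order of vanishing}

\begin{proposition}\label{p:finite-sector}
If $s=O(|x|^N)$ for every $N$, then $s\equiv0$ near the vertex.
\end{proposition}

\begin{proof}
Suppose not. In logarithmic coordinates let $d_1,d_2$ be regularized distances to the two sides, obtained by mollifying $\theta_i$ at a scale proportional to the distance. As $t\to\infty$,
\[
d_i=(1+o(1))|\theta-\theta_i|,\qquad Dd_i=\pm D\theta+o(1),\qquad d_i^{j-1}|D^jd_i|=o(1)\quad(j=2,3).
\]
Put $\beta=\beta_0/6$. For $\delta>0$ apply Lemma \ref{l:select} with
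\[
\Psi=t+\delta\big(d_1^{1+\beta}+d_2^{1+\beta}\big),\qquad\omega=d_1^{1/2}+d_2^{1/2}.
\]
The maxima are attained because $s$ tends to zero at the sides. Let $\delta\to0$. For each $\delta$ take $\tau$ so large that $\eps(2|x_*|)^{1/2}+e^{-t_*}=o(\delta)$. We have
\[
s\le s_*e^{\phi_0},\qquad\phi_0=-\tau\Psi+\sqrt\tau\,\omega+\text{const},\qquad\phi_0(x_*)=0.
\]
Put $d_*=\min_id_i(x_*)$ and $A=\tau d_*$. After passing to a subsequence there are two cases.

\emph{Case 1: $A$ is bounded.} Dilate the logarithmic coordinates by $\tau$ about the nearest point of a side. The domains converge to a half-plane. After reflecting the coordinates if necessary, $s/s_*\le Ce^{a+\sqrt b}$ on compact sets, up to a factor tending to $1$. By Lemma \ref{l:dirichlet}, $s/s_*$ tends to zero at the boundary uniformly along the sequence. In particular $x_*$ stays away from the boundary. The blow-up is a nontrivial element of $\mathscr H$ with $|w|\le Ce^{a+\sqrt b}$. This contradicts Lemma \ref{l:half}(b).

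\emph{Case 2: $A\to\infty$.} Dilate the logarithmic coordinates by $1/d_*$ about $x_*$. We have $\Delta d_i^{1+\beta}\ge cd_i^{\beta-1}$ and $\Delta d_i^{1/2}\le-cd_i^{-3/2}$. So near $x_*$ the function $\phi_0$ satisfies the bounds of Lemma \ref{l:carleman}, with $c_0$ independent of $\delta$ and
\[
H=\delta Ad_*^\beta+A^{1/2}.
\]
In $\R^{2+n}$ use as unit of length a small fixed multiple $r_0$ of $e^{-t_*}d_*$. In these units, Lemma \ref{l:select}(b) gives
\begin{equation}\label{e:smalls}
\sup_{D_\mu(x_*)}s\le e^{-t_*}d_*\,\mu^K\qquad\text{for }1/A\le\mu\le4.
\end{equation}

We first improve the flatness. By Proposition \ref{p:approx}, the support over $D_2(x_*)$ is within $Ce^{-t_*}d_*$ of a minimal graph $\varphi$ with $\|D\varphi\|_{C^3}\le C(\eps+e^{-t_*})$. (Here and below the radii are adjusted by fixed factors through the choice of $r_0$.) By (ii), in any disk of radius $r$ the map $\varphi$ is within $Cd_*^{\beta_0}$ of one affine map on a set of proportion at least $1/q$. The Remez inequality for the quadratic Taylor polynomial gives $|D^2\varphi|\le C(r+d_*^{\beta_0}r^{-2})$. Take $r$ comparable to $d_*^{\beta_0/3}$, and form the geometric mean with the previous bound. Thus the support lies within
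\[
\kappa=o(\delta)\,d_*^\beta,\qquad\text{where }\kappa\ge(\eps+e^{-t_*})d_*,
\]
of an affine graph of small slope. In particular $\kappa A/H\to0$.

Put $\lambda=H^{-1/2}A^{1/100}$. Since $A^{1/2}\le H\le2A$, we have $\lambda\to0$, $A\lambda\to\infty$, $H\lambda/A\to0$ and $A\lambda\le A^{4/5}$. Also $1/\tau\le d_*\le C$. So \eqref{e:tiny} holds again, with $s_*$ measured in the original units.

Apply Proposition \ref{p:approx} on the disk of radius $C\lambda$ about $x_*$, with $\sigma=s_*e^{CA\lambda}/r_0$. Hypothesis \eqref{e:hyp} follows from $s\le s_*e^{\phi_0}$ for $\mu\le\lambda$, and from \eqref{e:smalls} for $\mu\ge\lambda$. In the dilated logarithmic coordinates, the metric satisfies $|g-I|=o(1)$ and $\|Dg\|_{C^1}\le C\kappa$.

As in Proposition \ref{p:finite-flat}, $|u|\le C(s_*/r_0)e^{\phi_0}$, and $s\ge s_*/2$ on a disk of radius $c/A$. Lemma \ref{l:carleman} with $\Sigma=\{x_*\}$ gives
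\[
cHA^{-2}\le CA^2\big(e^{-cA^{1/50}}+s_*^{\gamma/16}\big).
\]
By Lemma \ref{l:select}(a), this is false for large $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sector}(a)]
Suppose $s\not\equiv0$ near the vertex, and let $f(t)=\log S(e^{-t})$. By Proposition \ref{p:finite-sector}, $I=\liminf(-f/t)$ is finite. If $I>1$, take $\nu<I-1$ and blow up in the coordinate $\zeta$ at the scales $e^{-t'}$ of Remark \ref{r:peaks}. By Lemma \ref{l:dirichlet}, the limit is nontrivial and belongs to $\mathscr H$. By \eqref{e:peak}, it has polynomial growth and is $O(|\zeta|^{I-\nu})$ at $0$. This contradicts Lemma \ref{l:half}(a).
\end{proof}

\subsection{Connected sheets approach each other superlinearly}
We work in the coordinate $\zeta$. For $z\in\R$ and $0\le4\eta<\rho$ define the box
\[
K(z,\rho,\eta)=(z-\rho,z+\rho)\times(\eta,\rho).
\]
Its \emph{core} is $K(z,\rho/2,2\eta)$. A \emph{component over $K$} is a connected component of the part of $\spt T$ over $K$. By Chang's theorem, components are relatively open and path connected, so each carries an integral minimizer.

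Suppose a component meets the fiber over a point $\zeta$ with $D_{b/2}(\zeta)\subset K$; this includes every point of the core. By Assumption \ref{a:sector}(i) it then has positive multiplicity. Hence it meets every fiber over $K$. The multiplicities of such components add up to at most $Q$. We write $s_X$ for the fiber diameter of $X$.

\begin{proposition}\label{p:split}
For small $\rho$, every component $X$ over $K(0,\rho,0)$ satisfies $s_X\le C\rho^{5/4}$ on the core.
\end{proposition}

\begin{proof}
Dilate $\zeta$ so that $\{|\zeta|\le4\}$ is as close to the vertex as needed. For $\eta>0$ let $\Sigma(z,\rho,\eta)$ be the supremum of $s_X(\zeta)b^{-1/2}$, over all components $X$ over $K(z,\rho,\eta)$ and all $\zeta$ in the core. For $\eta_0>0$ put
\[
\mathcal M=\sup\ \Sigma(z,\rho,\eta)\Big(\frac{1-|z|}\rho\Big)^{3/4}\min\Big\{1,\frac\eta{\eta_0}\Big\}^{3/8},
\]
the supremum being over $0<4\eta<\rho\le1-|z|$. Lemma \ref{l:dirichlet} gives $\Sigma\le C\rho^{7/16}$, so $\mathcal M<\infty$.

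We claim that a triple realizing at least half of $\mathcal M>0$ has $\rho\ge c(1-|z|)$, with $c$ independent of $\eta_0$. Then $\mathcal M\le C$. Taking $\eta_0=\eta$ gives $\Sigma(0,\rho,\eta)\le C\rho^{3/4}$ for all $\eta$. A path joining two points of a component over $K(0,\rho,0)$ stays over some $K(0,\rho,\eta)$. So the proposition follows from the claim.

Suppose the claim fails along a sequence in which the flatness constants tend to zero and $\rho/(1-|z|)\to0$. Normalize $z=0$ and $\rho=1$. By near maximality, for bounded $z'$ and $\rho'$ we eventually have
\begin{equation}\label{e:nearmax}
\Sigma(z',\rho',\eta')\le4\rho'^{3/4}\max\{1,\eta/\eta'\}^{3/8}\,\Sigma(0,1,\eta).
\end{equation}
Choose a component $X$ over $K=K(0,1,\eta)$ and a point $\zeta_*=a_*+ib_*$ of the core, such that $s_*=s_X(\zeta_*)\ge\frac12b_*^{1/2}\,\Sigma(0,1,\eta)$.

\emph{Step 1: the blow-up.} Let $X_{R,R'}$ be the component over $K(0,R,\eta/R')$ containing $X$. Its multiplicity is nondecreasing in $R,R'$ and at most $Q$. Along a subsequence it is therefore constant for $R_0\le R,R'\le R_j$, where $R_0\ge2$ is fixed and $R_j\to\infty$ slowly. Then $\hat X=X_{R_j,R_j}$ coincides with $X_{R,R'}$ over the core of $K(0,R,\eta/R')$. By \eqref{e:nearmax},
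\[
s_{\hat X}(\zeta)\le Cs_*(1+|\zeta|)^{3/4}(1+\eta/b)^{3/8}(b/b_*)^{1/2}\qquad\text{on }K(0,R_j/4,4\eta/R_j).
\]
Blow up $\hat X$ about $a_*$ at the scale $b_*\ge2\eta$, normalizing by $s_*$. The limit is a nontrivial $w\in\mathscr H$ of polynomial growth. By Lemma \ref{l:half}(a), its distinct sheets are maps $b\,v_i$, and there are at least two. If $b_*\to0$, we would have $|w|\le C(b^{1/2}+b^{1/8})$, which is impossible. So $b_*\ge c>0$.

Fix a small $\vartheta<c$. Over $K(0,2,\vartheta/8)$, the set $\hat X$ eventually splits into relatively open and closed groups, one for each sheet $b\,v_i$. At height $b$, distinct groups are at least $c's_*b$ apart, with $c'$ independent of $\vartheta$. Each group has fiber diameter $o(s_*)$, so $X$ meets at least two groups. If $\eta\ge\vartheta/8$, this contradicts the connectedness of $X$.

\emph{Step 2: the groups extend downwards.} Let $\eta<\vartheta/8$, and consider the boxes $K'=K(z',\vartheta,\eta/2)$ with $|z'|\le1$. Their cores cover $K\cap\{b<\vartheta/2\}$. Let $Y\subset\hat X$ be a component over $K'$ which meets the core. By \eqref{e:nearmax}, $s_Y\le C\vartheta^{5/4}s_*$ on the core. On the upper part $\{b>\vartheta/4\}$ of the core, the groups are at least $c'\vartheta s_*/4$ apart. For small $\vartheta$, therefore, $Y$ lies in a single group over this upper part. Give $Y$ the label of that group.

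These labels are consistent. Indeed, suppose a point lies over two cores. Its component over the intersection of the two boxes has positive multiplicity, so it reaches the common upper part. We have thus extended the groups to a locally constant labeling of $X$ with at least two values. This contradicts the connectedness of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sector}(b)]
We use induction on $Q$. Suppose that for some small $\rho$, two components over $K(0,\rho,0)$ meet the core. Then near the vertex $T$ splits into two minimizers with disjoint supports and smaller multiplicities. Both satisfy Assumption \ref{a:sector}, so the induction hypothesis applies. Otherwise Proposition \ref{p:split} gives $S(\rho)\le C\rho^{5/4}$ for all small $\rho$. By part (a), $s\equiv0$ near the vertex. Hence $T$ is a multiple of one minimal graph there.
\end{proof}

\part{Local structure of the singularities}

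\section{Junctions with small opening angle}\label{s:thin}

Theorem \ref{t:book} needs the angle between the pages to be large compared with the distance from an open book. Near a plane of multiplicity $q/2$, the sheets may instead bend together by much more than that angle. The next result covers this case.

\begin{proposition}\label{p:thin}
There are $\beta,C>0$ such that for each $\eta>0$ there is $\eta'>0$ with the following property. Let $T$ be $\eta'$-flat over $D_4$ with multiplicity $Q=q/2$, and let $\sigma=\sup_{D_1}s>0$. Suppose $|s/\sigma-\diam w|\le\eta'$ on $D_4$, where $w$ is a linear book vanishing on the $x_1$-axis. Then:
\begin{itemize}
\item[(a)] over $[-1,1]^2$, the set $Z$ consists of book points and is a $C^1$ graph over the $x_1$-interval $[-1,1]$, with slope at most $\eta$;
\item[(b)] if $z$ is the projection of one of these points and $\rho\le1$, then over $D_\rho(z)$ the current is $\eta$-flat, and its support lies within $C\rho^{1+\beta}$ of at most $q$ affine graphs.
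\end{itemize}
\end{proposition}

\begin{proof}
Consider a sequence with $\eta'\to0$, so that $\sigma\to0$. By Proposition \ref{p:blowup}(b), the projection of $Z$ approaches the axis. By Proposition \ref{p:blowup}(a), it meets $D_{1/2}$, since a linear book is not an $\AQ$-minimizer. Fix $p\in Z$ over a point $z\in D_2$, and put $S(\rho)=\rho^{-1}\sup_{D_\rho(z)}s$. All estimates are uniform in $p$.

\emph{Step 1: the scales $\rho\ge\sigma^2$.} Let $\mathcal B$ be the family of functions $\diam w$ on $\overline D_1$ with supremum $1$, where $w$ is a linear book. Let $\mathcal N$ be the corresponding family for entire $\AQ$-minimizers which vanish at $0$ and have frequency at most $1$. The two families are compact and disjoint. Call a dyadic $\rho$ \emph{good} if $s(z+\rho\,\cdot)/(\rho S(\rho))$ is within $\delta$ of $\mathcal B$. Here $\delta$ is any fixed small number, less than the distance between the families.

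Suppose all dyadic scales in $(\rho,1]$ are good, with $\rho\ge\sigma^2$. Consecutive values of $S$ have ratio $1+O(\delta)$. So, with $\nu=C\delta$,
\begin{equation}\label{e:slow}
(\rho'/\rho'')^\nu\le S(\rho')/S(\rho'')\le(\rho''/\rho')^\nu\qquad\text{for dyadic }\rho\le\rho'\le\rho''\le1.
\end{equation}
In particular $S\le C\sigma^{1-2\nu}$ on these scales. Apply Proposition \ref{p:approx} successively at the dyadic scales $\rho'$. By \eqref{e:centers}, consecutive minimal graphs differ by $C\rho'S^{1+\gamma/2}$. Interior estimates for their differences give, on a smaller disk,
\begin{equation}\label{e:tele}
|D\varphi_{\rho'}|\le C\eta'+C\sigma,\qquad\rho'|D^2\varphi_{\rho'}|\le C\eta'\rho'+C\sigma^{1+\gamma/4},
\end{equation}
if $\nu$ is small compared with $\gamma$. These bounds also supply the flatness needed at the next scales.

Suppose $\rho\ge\sigma^2$ is the first bad scale. Then $\rho\to0$. By \eqref{e:slow}, the blow-up at this scale is entire, with growth exponent $1+\nu$. It vanishes at $0$ by Proposition \ref{p:blowup}(b). Since $2\rho$ is good, it is not an $\AQ$-minimizer. By Lemma \ref{l:plane}(b) it is a linear book, so $\rho$ is good, a contradiction. As $\delta$ was arbitrary, every blow-up at scales in $[\sigma^2,1]$ is a linear book.

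\emph{Step 2: these books have horizontal spine.} Fix a scale $\rho_1\in[\sigma^2,1]$, rescale it to be of unit size, and put $\sigma_1=S(\rho_1)$. Let $(\varphi,u)$ be a $C\sigma_1$-approximation. For $\rho\ge\sigma_1^{\gamma/100}$, the rescaling of $u$ by $\rho$ is a $CS(\rho)$-approximation, with a smaller exponent. Here we use \eqref{e:outer} for the energy bound.

Choose linear coordinates centered at $z$ in which $g(z)=I$. Let $\Phi_\rho$ be the mean of $G_{11}-G_{22}-2iG_{12}$ against a fixed radial mollifier $\psi_\rho$ of radius $\rho$. The difference $\psi_\rho-\psi_{\rho/2}$ equals $\bar\partial X$, for a field $X$ supported in $D_\rho$ with $|X|\le C/\rho$ and $|DX|\le C/\rho^2$. So \eqref{e:inner} gives
\[
|\Phi_\rho-\Phi_{\rho/2}|\le C\kappa\rho\,S(\rho)^2+C\sigma_1^{2+\gamma/8}\rho^{-2},\qquad\kappa=o(1).
\]
By \eqref{e:slow}, the sum over dyadic $\rho\ge\sigma_1^{\gamma/100}$ is $o(\sigma_1^2)$. By Proposition \ref{p:blowup}(c), $\Phi_\rho=-(c+o(1))S(\rho)^2e^{-2i\vartheta}$, where $c$ is comparable to $1$ and $\vartheta$ is the direction of the spine at scale $\rho$. So this direction changes by $o(1)$ over the whole range. A bounded number of such ranges covers $[\sigma^2,1]$. Hence all the spines tend to the $x_1$-axis.

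\emph{Step 3: the scales $\rho\le\sigma^2$.} At the scale $\sigma^2$, \eqref{e:tele} shows that the minimal graph is affine up to an error $o(S)$. So the rescaled support is within Hausdorff distance $o(S)$ of an open book through $p$. This book has two pages at an angle comparable to $S$. Therefore $\mathbb E=o(\mathbf E^p)$ and $\mathbb E\le\sigma$, and Theorem \ref{t:book} applies at $p$.

Thus $Z$ is a relatively closed $C^1$ curve of book points with nearly horizontal tangents. Each of its components is a graph over the $x_1$-axis. Two components would give two points of $Z$ with the same $x_1$ coordinate. If their distance is at most $\sigma^2/2$, this contradicts Theorem \ref{t:book}(c). Otherwise it contradicts Step 2 and Proposition \ref{p:blowup}(b). This proves (a).

For $\rho\ge\sigma^2$, \eqref{e:tele} puts the support within $C\rho(\rho+\sigma^{1/2})\le C\rho^{5/4}$ of one affine graph. For $\rho\le\sigma^2/2$, Theorem \ref{t:book}(b) gives the bound $C\sigma^{1/4}\rho(\rho/\sigma^2)^\beta$ from nearly horizontal pages. This is at most $C\rho^{1+\beta}$ if we take $\beta\le1/8$. In both ranges $T$ is $o(1)$-flat. This proves (b).
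\end{proof}

\section{The tangent cone at a point}\label{s:cone}

\begin{proposition}\label{p:unique}
The tangent cone of $T$ at any $p\in\spt T$ is unique.
\end{proposition}

\begin{proof}
Let $p=0$ and $\Theta=\Theta(T,0)$, and fix a tangent cone $\mathbf C$. Put
\[
W(t)=e^{2t}\|T\|(\B_{e^{-t}})-\pi\Theta,\qquad\Delta_j=W(j)-W(j+1)\ge0.
\]
Let $c_t$ be the slice of $T$ by $\partial\B_{e^{-t}}$, rescaled to the unit sphere. Radial projection and the monotonicity formula bound the flat distance mod$(q)$ between two slices with parameters in $[j,j+1]$ by $C\sqrt{\Delta_j}$.

Fix a small $\delta$. Consider intervals $[t_0,t_1]$, with $t_0\to\infty$, on which $c_t$ is within $\delta$ of the link of $\mathbf C$. It suffices to prove that
\begin{equation}\label{e:sum}
\sum_{t_0\le j\le t_1-1}\sqrt{\Delta_j}\to0.
\end{equation}
Indeed, starting from scales along which $T$ converges to $\mathbf C$, the slices then never leave the $\delta$-neighborhood and converge to the link.

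Since $W\to0$, the slices stay $2\delta$-close on $[t_0-R,t_1+R]$ for some $R\to\infty$. By compactness, on the corresponding annuli $T$ is close to $\mathbf C$ in support and mass. It splits into parts, one for each component of the link.

\emph{Step 1: junction points of a slice.} Near a component with vertices, Corollary \ref{c:book} shows that $Z$ meets each sphere exactly once near each vertex. Near a circle of multiplicity less than $q/2$, $Z$ is empty.

Consider the part near a circle of multiplicity $q/2$, as a minimizer over an annulus in its plane. Let $S(t)$ be the supremum of $s/|x|$ over $|\log|x|+t|\le1$. Fix $\nu<1/Q!$. For $t\in[t_0,t_1]$, let $t'\in[t_0-R,t_1+R]$ maximize $S(t')e^{-\nu|t'-t|}$.

Suppose $t'$ is at least a large fixed distance $R_0$ from the endpoints and $S(t')>0$. In the limit $\delta\to0$, $R_0\to\infty$, the blow-up at $t'$ is a minimizer on $\R^2\setminus\{0\}$ with $|w|\le C\max\{|x|^{1-\nu},|x|^{1+\nu}\}$. The origin is removable, since it has zero capacity. By Lemma \ref{l:plane}(a) and frequency monotonicity, $w$ is homogeneous of degree $1$. So $S$ is nearly constant near $t'$, which forces $|t'-t|\le1$. If $w$ has no zero ray, the sphere of radius $e^{-t}$ misses $Z$. Otherwise Proposition \ref{p:thin} shows that it meets $Z$ in exactly two nearly antipodal points.

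In the remaining case,
\[
S(t)\le e(t):=e^{-\nu(R-R_0)}\big(e^{-\nu(t-t_0)}+e^{-\nu(t_1-t)}\big).
\]
Glue the minimal graphs of Proposition \ref{p:approx} with a partition of unity. This shows that this part of $c_t$ lies within $Ce(t)$ of a smooth curve of bounded curvature. Replace it by its nearest point projection, a multiple of that curve. This increases the length by at most $Ce(t)$ and sweeps out an area of at most $Ce(t)$.

Put $e_j=e(j)$; note that $\sum_j\sqrt{e_j}\to0$. Choose a typical $t\in[j,j+1]$ with $-W'(t)\le2\Delta_j$, and let $c$ be the modified slice. The coarea formula gives $\M(c_t)\le2\pi\Theta+2W(t)-W'(t)$, so
\begin{equation}\label{e:upper}
\M(c)\le2\pi\Theta+2W(t)+C(\Delta_j+e_j).
\end{equation}
The current $c$ is integral. Its boundary is divisible by $q$ and supported on boundedly many, uniformly separated points.

\emph{Step 2: a competitor.} Decompose $c$, without loss of mass, into arcs joining these points and closed curves. Let $l_0$ be the total length of the closed curves shorter than $1$. Each of these, of length $l$, bounds a cone of area at most $l/4$. The rest of $c$ is the image of a finite metric graph $\Gamma$ under a unit speed map $f$. Subdivide $\Gamma$ into edges of lengths between a fixed positive constant and $1/2$. Only finitely many combinatorial types occur. Put
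\[
\eps=\sup\Big\{\int_\Gamma f'\cdot V'-f\cdot V:\ \|V\|_{H^1(\Gamma)}\le1\Big\}.
\]
The map $(r,\xi)\mapsto rf(\xi)+r(1-r)V(\xi)$ on the cone over $\Gamma$ spans $f$ mod$(q)$. Its area is at most its energy, hence at most
\[
\tfrac12\operatorname{length}(\Gamma)+\tfrac16\int_\Gamma(f'\cdot V'-f\cdot V)+C\|V\|_{H^1}^2.
\]
Optimizing in $V$ and using the minimality of $T$, we obtain
\begin{equation}\label{e:lower}
\pi\Theta+W(t)\le\tfrac12\M(c)-c'(\eps^2+l_0)+Ce_j.
\end{equation}
With \eqref{e:upper}, this gives $\eps^2+l_0\le C(\Delta_j+e_j)$ and $\M(c)\to2\pi\Theta$.

\emph{Step 3: the \L ojasiewicz inequality.} On an edge of length $l$, let $\bar f$ be the shortest geodesic with the same endpoints, parametrized at constant speed $k\le1$. Put $V=f-\bar f$. We have $\bar f''=-k^2\bar f$ and $f\cdot V=-\bar f\cdot V=\frac12|V|^2$. Therefore
\[
\int f'\cdot V'-f\cdot V=\int|V'|^2-\tfrac{1+k^2}2|V|^2,\qquad l(1-k^2)=\int|V'|^2-k^2|V|^2.
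\]
By the Poincar\'e inequality, $\|V\|_{H^1}\le C\eps$ and $1-k\le C\eps^2$.

Let $L$ be the total length of the geodesic polygon $\bar f$, as a function of its vertices. The estimates just obtained give $|\M(c)-L|\le l_0+C\eps^2$. The first variation formula and the definition of $\eps$ give $|\nabla L|\le C\eps$. The vertices range in a compact set near which $L$ is real-analytic. By \L ojasiewicz's inequality \cite{L}, there are a finite set $\mathcal C$ and $\vartheta\in(0,1)$ with $\dist(L,\mathcal C)\le C|\nabla L|^{1+\vartheta}$. Since $L\to2\pi\Theta$ and $\nabla L\to0$, the nearest element of $\mathcal C$ is eventually $2\pi\Theta$. So \eqref{e:lower} gives
\[
W(j+1)\le C(\Delta_j+e_j)^{(1+\vartheta)/2}.
\]
If $\Delta_j>e_j$, it follows that $W(j)\le C\Delta_j^{(1+\vartheta)/2}$. With $\vartheta'=\vartheta/(1+\vartheta)$, concavity then gives $\sqrt{\Delta_j}\le C(W(j)^{\vartheta'}-W(j+1)^{\vartheta'})$. Otherwise $\sqrt{\Delta_j}\le\sqrt{e_j}$. Summing proves \eqref{e:sum}.
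\end{proof}

\section{Proof of Theorems \ref{t:global} and \ref{t:local}}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $p=0$ and let $\mathbf C$ be the tangent cone. By Proposition \ref{p:unique}, near $0$ the set $\spt T\setminus\{0\}$ lies in disjoint conical neighborhoods of the components of the link. So $T$ splits into minimizers whose supports meet only at $0$, and we may assume that the link is connected.

Suppose first that $Z$ misses a punctured ball. Then $T$ is an integral minimizer in the whole ball, since its boundary cannot be supported at a point. Chang's theorem gives summands of the form (a). This covers in particular the circles of multiplicity less than $q/2$.

\emph{Case 1: the link has vertices.} Apply Corollary \ref{c:book} along the singular rays of $\mathbf C$, at all small scales. Then $Z\setminus\{0\}$ consists of one $C^1$ arc $\Gamma_v$ of book points for each vertex $v$, with tangent tending to $v$. Let $\Sb_v$ be the book tangent to $\mathbf C$ at $v$. By Theorem \ref{t:book}, for $z\in\Gamma_v$ and all $\rho\le c|z|$, the set $\spt T\cap\B_\rho(z)$ lies within $o(1)\rho$ of $z+\Sb_v$ as $z\to0$.

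Thus near the arcs, $\spt T\setminus Z$ lies in disjoint thin wedges around the pages. Away from the arcs it is close to the faces of $\mathbf C$. So $T$ splits off $Z$ into disjoint parts $T_e$, one for each edge $e$ of the link.

Project $T_e$ to the plane containing $e$. It is an integral minimizer over the sector bounded by the projections of the two arcs at the ends of $e$. The wedges give Assumption \ref{a:sector}(i). Theorem \ref{t:book}(b), applied at the nearest point $z$ of an arc and at the scale $c|z|$, gives Assumption \ref{a:sector}(ii). By Theorem \ref{t:sector}(b), each $T_e$ is a sum of multiples of disjoint minimal graphs.

\emph{Book points.} If $0$ is a book point, we are in Case 1, and $Z$ is a $C^{1,\beta}$ curve through $0$. By the Kellogg--Warschawski theorem, $|\zeta|$ and $|x|$ are comparable for each $T_e$. Theorem \ref{t:book}(b) gives $s\le C|x|^{1+\beta}$ for $T_e$. By Theorem \ref{t:sector}(a), $s\equiv0$ near $0$. So $T_e$ is a multiple of a single minimal graph $M_e$.

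At each nearby $z\in Z$, the rescalings of $M_e$ therefore converge to a single page of the tangent cone at $z$. Theorem \ref{t:book}(b) holds with uniform constants at these points. Together with interior estimates, it shows that $M_e$ is $C^{1,\beta}$ up to $Z$. The $M_e$ are at least three in number, have distinct conormals, and satisfy the balancing condition.

Krummel \cite[Theorem A]{K} proves the following. Suppose a stationary varifold consists of at least three $C^{1,\beta}$ submanifolds with integer multiplicities and a common boundary, not all tangent to one plane. Then the boundary is real-analytic, and so are the submanifolds up to the boundary. This proves the last assertion of the theorem.

Now apply that assertion at the points of the arcs $\Gamma_v$ in Case 1. Near such a point, each of the graphs found there coincides with one of the analytic sheets. This gives all the properties in (b). The arcs have finite length, because they are nearly radial.

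\emph{Case 2: $\mathbf C=Q\cur{\R^2\times\{0\}}$ with $Q=q/2$.} Here $T$ is a minimizer over a small disk. If $s\equiv0$ near $0$, it is a multiple of a minimal graph. Otherwise put $f(t)=\log\sup_{|x|\le e^{-t}}s$. By Proposition \ref{p:finite-flat}, $I=\liminf(-f/t)$ is finite, and $I\ge1$.

Choose $\nu>0$ so that $[I-\nu,I+\nu]$ contains no element of $\frac1{Q!}\mathbb N$ other than possibly $I$. Let $t'$ be as in Remark \ref{r:peaks}. By \eqref{e:peak}, every blow-up along the scales $e^{-t'}$ is entire and nontrivial. Its frequency is at least $I-\nu$ at $0$ and at most $I+\nu$ at infinity. By Lemma \ref{l:plane}(a), it is homogeneous of degree $I$. Hence $f(t'')+It''$ is asymptotically constant for $t''$ near $t'$. The choice of $t'$ then forces $t'-t\to0$. So every blow-up at $0$, along any sequence of scales, is homogeneous of degree $I$.

Consider the ratio $\inf_{\partial D_r}s/\sup_{D_r}s$. It changes by $o(1)$ as $r$ varies by a bounded factor. By Lemma \ref{l:plane}(a) and compactness, its limit values lie in $\{0\}\cup[c,1]$ for some $c>0$. So either no blow-up has a zero ray, or all do.

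In the first case $Z$ misses a punctured ball, by Proposition \ref{p:blowup}(b), and we are done. In the second case, every blow-up has $2I$ zero rays, along which its tangent maps are linear books. Apply Proposition \ref{p:thin} near these rays, at a small fixed multiple of each scale. It shows that $Z\setminus\{0\}$ consists of $2I$ arcs of book points. Since $\eta$ is arbitrary, their projections are curves $\theta=\theta_k(t)$ with $\theta_k'\to0$ and $\theta_{k+1}-\theta_k\to\pi/I$.

Over each sector between consecutive curves, $T$ is integral. Proposition \ref{p:thin}(b), with $\eta$ tending to $0$, gives Assumption \ref{a:sector}(i). With one fixed $\eta$, it gives Assumption \ref{a:sector}(ii). Theorem \ref{t:sector}(b) now decomposes $T$ into disjoint minimal graphs over these sectors. The result for book points gives the remaining properties in (b), as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
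By Theorem \ref{t:local}, every point has a punctured neighborhood containing only regular points and book points. The book points there form finitely many analytic arcs of finite length. Near a book point the singular set is one analytic curve. This proves (a), (b) and (c).

Near any point, $\spt T$ is a union of finitely many disks meeting at their centers and finitely many triangles glued along sides issuing from that point. So it is homeomorphic to a cone over a finite graph. Each piece is orientable and has boundary of finite length. This proves (d).
\end{proof}

\end{document}
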